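\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rg}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\per}{per}

\title{The law of multiplicative chaos is analytic in the coupling constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the real multiplicative chaos $\wick{e^{\gamma X}}$ of a log-correlated Gaussian field on a surface. We prove that the Laplace transform, the negative moments and the density of its total mass are analytic in $\gamma$ throughout the subcritical phase, also in the presence of insertions. It follows that the correlation functions of Liouville conformal field theory on every closed surface are analytic in the coupling constant, and hence continue to non-real values of the central charge. The proof uses neither complex chaos nor exact solvability.
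\end{abstract}

\section{Introduction}

Let $U$ be an open subset of a closed connected Riemannian surface $\Sigma$, for instance a planar domain or $\Sigma$ itself. Let $X$ be a centred Gaussian field on $U$ whose covariance $G$ is smooth off the diagonal and, in every conformal chart, has the form
\[
G(x,y)=\log\frac1{|x-y|}+g(x,y)
\]
with $g$ smooth. We assume that $X$ is nondegenerate:
\begin{equation}\label{E:nondeg}
\E[X(f)^2]>0\quad\text{for every nonzero real } f\in C_c^\infty(U).
\end{equation}
Let $\sigma$ be a measure with compact support $K\subset U$ such that, for some $d\in(0,2]$ and $A,r_0>0$,
\begin{equation}\label{E:reg}
A^{-1}r^d\le\sigma(B(x,r))\le Ar^d,\qquad x\in K,\ r\le r_0 .
\end{equation}
The main examples are area on $\Sigma$ or on a Lipschitz domain ($d=2$) and length on a smooth curve ($d=1$). Fix distinct points $z_1,\dots,z_N\in K$, $N\ge0$, called insertions. Put $h_l=G(z_l,\cdot)$ for $l\le N$, and let $h_{N+1},\dots,h_{N'}$ be smooth real functions on $U$. For $\theta=(\gamma^2,a_1,\dots,a_{N'})$ in
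\[
\Omega=\{\theta\in\R^{1+N'}:\ 0<\gamma^2<2d,\ \ a_l<d+\gamma^2/2\ \text{ for } l\le N\},
\]
and with $\gamma>0$, the multiplicative chaos
\[
M(dx)=M_\theta(dx)=w(x)\,\wick{e^{\gamma X(x)}}\,\sigma(dx),\qquad w=\exp\Big(\sum_{l\le N'}a_lh_l\Big),
\]
is a nonzero finite random measure \cite{Kahane,BP}. Its total mass is denoted by $|M|$.

Can the law of $|M|$ be continued analytically in $\gamma$? The natural attempt is to substitute the complex chaos, which is pathwise holomorphic in $\gamma$ \cite{JSW,Lacoin,Jego}. Aru, Jego and Junnila tested this attempt at imaginary $\gamma$. They proved that imaginary chaos has a smooth \cite{AJJ1} and everywhere positive \cite{AJJ2} density, so that its absolute moments of order $-2$ and below are infinite. They also showed that, on the circle, the continuation of the Fyodorov--Bouchaud formula does not in general give the moment of order $-1$. The Laplace transform is obstructed even next to the real axis: for a single standard Gaussian $\xi$, we have $\E|\exp(-e^{\gamma\xi})|=\infty$ unless $\gamma$ is real or purely imaginary. Our main result is that the continuation exists nonetheless.

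\begin{theorem}\label{T:main}
There is an open set $\widetilde\Omega\subset\C^{1+N'}$ containing $\Omega$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For every $t>0$, the function $\theta\mapsto\E[e^{-t|M_\theta|}]$ extends holomorphically to $\widetilde\Omega$.
\item The function $(\theta,s)\mapsto\E[|M_\theta|^{-s}]$ extends holomorphically to $\widetilde\Omega\times\{\operatorname{Re}s>0\}$.
\item The mass $|M_\theta|$ has a density $\varrho_\theta$, and $(\theta,u)\mapsto\varrho_\theta(e^u)$ extends holomorphically to $\widetilde\Omega\times\C$.
\end{enumerate}
\end{theorem}

In particular, for $w=1$, the laws of $|M|$ for $\gamma$ in any small interval determine the law for every subcritical $\gamma$. The law has no singularity at the $L^2$ threshold $\gamma=\sqrt d$, or at any other value where a positive moment blows up.

\medskip

The case that motivates the insertions is Liouville conformal field theory \cite{DKRV,GRV}. Put $Q=\gamma/2+2/\gamma$, and let $\chi(\Sigma)$ be the Euler characteristic. The definition of the correlation functions is recalled in Section~\ref{SS:liouville}.

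\begin{theorem}\label{T:liouville}
On every closed Riemannian surface, for distinct points $z_1,\dots,z_N$ and any cosmological constant $\mu>0$, the Liouville correlation function $\langle V_{\alpha_1}(z_1)\cdots V_{\alpha_N}(z_N)\rangle$ extends to a holomorphic function of $(\gamma,\alpha_1,\dots,\alpha_N)$ on a complex neighbourhood of the Seiberg region
\[
0<\gamma<2,\qquad \alpha_l<Q\ \text{ for all } l,\qquad \sum_l\alpha_l>Q\chi(\Sigma).
\]
\end{theorem}

The central charge is $1+6Q^2$, so this defines the correlation functions for complex central charge near any point of $(25,\infty)$. It also means that an analytic identity between correlation functions, once proved for an open set of real parameters, holds on the whole connected set where its terms are defined.

\medskip

Analyticity in the weights $\alpha_l$ at fixed $\gamma$ was proved by Kupiainen, Rhodes and Vargas \cite{KRV}. To our knowledge, analyticity in $\gamma$ was previously known only as a by-product of exact formulas, such as those for the circle \cite{Remy}, the interval \cite{RZ} and three points on the sphere \cite{KRV}. In physics it is a standing assumption, and Liouville theory is considered for complex central charge from the outset \cite{Ribault}. The bootstrap of \cite{GKRV} writes all correlation functions as spectral integrals of conformal blocks. Deducing Theorem~\ref{T:liouville} from it would require uniform bounds on the blocks at complex central charge, and would say nothing about other fields or reference measures. The closest general results are the pathwise ones quoted above, most recently Jego's bounds on all $\gamma$-derivatives of the chaos \cite{Jego}.

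Our set $\widetilde\Omega$ is a neighbourhood of the real parameters. We do not claim that it reaches imaginary $\gamma$, and we do not treat fields in dimension three or more.

\medskip

The probabilistic input is a decoupling estimate for masses at many places and scales. By \eqref{E:reg}, we can fix $\kappa\in(0,1/4)$ and a small $\rho_0>0$ such that, for $x\in K$ and $\rho\le\rho_0$, some $y\in K$ satisfies $2\kappa\rho\le\dist(x,y)\le\rho/2$. Define the ring
\[
\Rg(x,\rho)=\{y:\kappa\rho\le\dist(x,y)\le8\rho\}.
\]
Call a finite family $(x_i,r_i,\rho_i)$, with $x_i\in K$ and $0<r_i\le\rho_i\le\rho_0$, \emph{admissible} if
\begin{itemize}
\item $\dist(x_i,z_l)\ge16\rho_i$ for all $i$ and $l$;
\item for $i\ne j$ with $\rho_j\le\rho_i$, the closed ball $\bar B(x_j,8\rho_j)$ is disjoint from $\bar B(x_i,r_i)\cup\Rg(x_i,\rho_i)$.
\end{itemize}
The rings of such a family are disjoint, but they may be nested.

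\begin{proposition}\label{P:decoupling}
Let $\Theta\subset\Omega$ be compact. There exist $p\in(1,3/2)$, $q>1$, $\eta>0$ and $C$ such that, for all $\theta\in\Theta$, all $n\geq1$ and all admissible families of size $n$,
\[
\Big\|\prod_{i=1}^n\Big(\frac{M(B(x_i,r_i))}{M(\Rg(x_i,\rho_i))}\Big)^p\Big\|_{L^q}\le C^n\prod_{i=1}^n\Big(\frac{r_i}{\rho_i}\Big)^{d+\eta}.
\]
\end{proposition}

Section~\ref{SS:strategy} outlines the argument and Section~\ref{SS:setup} collects preliminaries. Section~\ref{SS:det} contains a deterministic lemma about collections of balls. We prove Theorem~\ref{T:main} in Section~\ref{SS:proofT}, assuming Proposition~\ref{P:decoupling}, which is then proved in Section~\ref{SS:proofP}. Theorem~\ref{T:liouville} is deduced in Section~\ref{SS:liouville}.

\subsection{High level strategy}\label{SS:strategy}

We bound the $n$-th derivative of $\E[e^{-t|M|}]$ at real parameters by $C^nn!$. Direct differentiation in $\gamma^2$ produces terms such as $(\iint G\,dM\,dM)^ne^{-t|M|}$, which can be as large as $(2n)!$, so cancellations are needed.
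\begin{itemize}[leftmargin=*]
\item We cut the covariance into smooth pieces, each living on a ball of dyadic radius, or \emph{cell}. The $n$-th derivative becomes a sum over collections of $n$ cells.
\item In each collection we select disjoint innermost cells, the \emph{leaves}. The derivatives attached to all other cells are removed by Gaussian integration by parts, which accounts for the factor $n!$.
\item The derivative attached to a leaf $B$ produces $M(B)^2$. Together with $e^{-t|M|}$, this is bounded by a power of $M(B)/M(\Rg)$, where $\Rg$ is a ring around $B$ at roughly the scale where $B$ separates from the other leaves.
\item If the leaves are separated from each other over $L$ dyadic scales in total, these ratios contribute $2^{-(d+\eta)L}$, while there are only about $2^{dL}$ such collections.
\end{itemize}
The selection and the counting are Lemma~\ref{L:cells}, and the bound on the ratios is Proposition~\ref{P:decoupling}. Subcriticality is what makes $\eta$ positive. Organising an expansion by position and scale is the idea behind the phase cell expansions of constructive field theory \cite{GJ,BF}. The formula for the first derivative is Kahane's interpolation \cite{Kahane}.

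\subsection{Setup}\label{SS:setup}

From now on $\theta$ ranges over a compact set $\Theta\subset\Omega$. The constants $C,c,\eta>0$ may change from line to line and depend on $\Theta$ and the fixed data. They never depend on $t$, on the order of a derivative, or on a collection of cells.

Decreasing $r_0$, we may choose for each $x\in\Sigma$ a conformal coordinate $\psi_x$ on $B(x,r_0)$, with $\psi_x(x)=0$, that distorts distances by a factor of at most $2$. We obtain these coordinates from a finite atlas by affine maps. Fix an open neighbourhood $U'$ of $K$ with compact closure in $U$, and take $\rho_0$ much smaller than $r_0$ and $\dist(K,\Sigma\setminus U')$. Let $X_0$ be the zero-mean Gaussian free field on $\Sigma$, normalised so that its covariance $G_0$ has the same singularity as $G$. Then $G-G_0$ is smooth on $U\times U$.

\begin{lemma}\label{L:field}
\begin{enumerate}[label=(\roman*)]
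\item The fields can be coupled so that $X=X_0+R$ on $U'$, where $R$ is a difference of two smooth centred Gaussian fields on $\Sigma$.
\item There is a linear map $u\mapsto\xi_u$ from $H^1(\Sigma)$ to the Gaussian space of $X$ such that $\E[\xi_u^2]\le C\|u\|_{H^1}^2$ and $\E[\xi_uX(f)]=\int uf$ for all $f\in C_c^\infty(U')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the argument of \cite{JSW}. Cut off $G-G_0$ to a smooth symmetric kernel on $\Sigma$. Its positive and negative spectral parts are smooth, so they are covariances of smooth fields $R_+$ and $R_-$. With independent summands, $X+R_-$ and $X_0+R_+$ have the same law on $U'$.

For (ii), by the Riesz representation theorem it suffices to show that $\langle f,Gf\rangle\ge c\|f\|_{H^{-1}}^2$ for $f$ supported in $\overline{U'}$. This nonnegative form is an equivalent squared $H^{-1}$ norm plus a compact form. If the bound failed, a weak limit would give a nonzero $f\in H^{-1}$, supported in $\overline{U'}$, with $\langle f,Gf\rangle=0$. By Cauchy--Schwarz, $Gf=0$ on $U$. As $-\Delta Gf-2\pi f$ is smooth, $f$ is smooth, contradicting \eqref{E:nondeg}.
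\end{proof}

We also need some standard moment bounds (see \cite[Chapter 3]{BP}). We recall their proofs because we use uniformity in $\sigma$. Write $M^0=\wick{e^{\gamma X}}\sigma$ and
\[
\tau(p)=dp+\frac{\gamma^2}2p(1-p),\qquad \omega_k=\min\Big(1,\ \sup_xM(B(x,2^{-k}))\Big).
\]
Note that $\tau(p)>d$ exactly when $1<p<2d/\gamma^2$.

\begin{lemma}\label{L:moments}
\begin{enumerate}[label=(\roman*)]
\item If $0<p\le2$ and $p<2d/\gamma^2$ on $\Theta$, then $\E[M^0(B(x,r))^p]\le Cr^{\tau(p)}$.
\item For fixed $r,b>0$ and all $x\in K$, we have $\E[M^0(B(x,r))^{-b}]\le C$.
\item $\E[\omega_k]\le C2^{-\eta k}$ for all $k\ge0$.
\end{enumerate}
The constants in (i) and (ii) depend on $\sigma$ only through the constants in \eqref{E:reg}. The lower bound in \eqref{E:reg} is used only in (ii), inside the ball in question.
\end{lemma}

\begin{proof}
(i) On $B=B(x,r)$ the covariance is at least $\log(1/r)-C$. For $p\le1$, Kahane's convexity inequality therefore gives the claim by comparison with a spatially constant field. For $1<p\le2$, Girsanov's theorem and subadditivity over dyadic annuli give
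\[
\E[M^0(B)^p]=\int_B\E\Big[\Big(\int_Be^{\gamma^2G(y,\cdot)}dM^0\Big)^{p-1}\Big]\sigma(dy)\le Cr^d\sum_{2^{-k}\le4r}2^{k\gamma^2(p-1)-k\tau(p-1)}.
\]
Since $\tau(p-1)-\gamma^2(p-1)=\tau(p)-d>0$, the claim follows.

(ii) By Lemma~\ref{L:field}(i) and H\"older's inequality, we may replace $X$ by $X_0$. The ball contains of order $\delta^{-d}$ disjoint coordinate discs of radius $\delta$ centred on $K$. In each, decompose $X_0$ into a Dirichlet free field and a harmonic function. By (i), scaling and the Paley--Zygmund inequality, the chaos of the Dirichlet field gives the concentric half-size disc mass at least $c\delta^d$ with probability at least $c$. These events are independent. The harmonic parts have variance $O(\log(1/\delta))$, and their oscillations on the half-size discs have Gaussian tails. Hence, for large $v$,
\[
\P\big(M^0(B(x,r))<c\delta^{d+\gamma^2/2}e^{-\gamma v}\big)\le e^{-c\delta^{-d}}+C\delta^{-d}e^{-cv^2/\log(1/\delta)}.
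\]
Taking $\delta=v^{-2/d}$ gives $\P(M^0(B(x,r))<e^{-Cv})\le Ce^{-cv^2/\log v}$, which suffices.

(iii) Near $z_l$, the weight $w$ is comparable to $\dist(\cdot,z_l)^{-a_l}$. For small $p>0$ we have $\tau(p)>p\max(a_l,0)$, so summing (i) over annuli gives $\E[M(B(z_l,r))^p]\le Cr^{\eta}$. This controls the balls centred within $2^{1-\eps k}$ of an insertion. On the other balls $w\le C2^{C\eps k}$. Covering $K$ by $O(2^{dk})$ balls and using (i) with some $p>1$, we see that their largest mass has expectation at most $C2^{C\eps k-k(\tau(p)-d)/p}$. Now take $\eps$ small.
\end{proof}

\section{Proofs}

\subsection{A deterministic result}\label{SS:det}

Fix $k_0\ge4$ such that $2^{-k_0}$ is much smaller than $\rho_0$ and than the distances between insertions. For each $k\ge k_0$, choose a maximal $2^{-k}$-separated subset of $K$. A \emph{cell} $j$ consists of a level $k_j\ge k_0$ and a centre $x_j$ in the subset chosen for that level. We write $r_j=2^{-k_j}$ and $B_j=B(x_j,8r_j)$. We add one more cell $*$, the \emph{root}, with $r_*=1$ and $B_*=\Sigma$. By \eqref{E:reg}, a ball of radius $O(2^{-k})$ contains $O(2^{d\ell})$ centres of level $k+\ell$.

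For a multiset $S$ of cells, let $J$ be the largest level in $S$, with $J=0$ if $S$ contains only the root.

\begin{lemma}\label{L:cells}
To every multiset $S$ of $n\geq1$ cells one can assign an integer $L\ge0$, sets $\Lambda'\subset\Lambda$ of non-root cells occurring in $S$, and radii $(\rho_i)_{i\in\Lambda'}$, such that:
\begin{enumerate}[label=(\alph*)]
\item the balls $B_i$, $i\in\Lambda$, are disjoint, and if $J>0$ then one of them has level $J$;
\item the family $(x_i,8r_i,\rho_i)_{i\in\Lambda'}$ is admissible, and $\prod_{i\in\Lambda'}(r_i/\rho_i)\le C^n2^{-L}$;
\item for every $\eps>0$, at most $C_\eps^n2^{(d+\eps)L+\eps J}$ multisets have given values of $n$, $L$ and $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
All choices are made according to a fixed enumeration of the cells.

\textbf{Leaves.} Go through the non-root elements of $S$ in order of decreasing level. Keep $j$ if $\dist(x_j,x_i)\ge40r_j$ for every $i$ kept before it. Let $\Lambda$ be the set of kept cells, the leaves. Then
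\begin{equation}\label{E:leaves}
\dist(x_i,x_j)\ge40\max(r_i,r_j)\qquad\text{for distinct } i,j\in\Lambda,
\end{equation}
and (a) holds. Moreover, for every non-root $j\in S$ there is a leaf $i$ with $k_i\ge k_j$ and $\dist(x_i,x_j)<40r_j$.

Put $\Lambda_{k_0-1}=\emptyset$. For $k\ge k_0$, let $\Lambda_k\subset\Lambda$ be maximal subject to containing $\Lambda_{k-1}$ and to the points
\[
Z_k=\{z_1,\dots,z_N\}\cup\{x_i:i\in\Lambda_k\}
\]
being distinct and at mutual distance at least $40\cdot2^{-k}$. By maximality, the centre of every leaf is at distance less than $40\cdot2^{-k}$ from $Z_k$. Let $b_i\le\infty$ be the first $k$ with $i\in\Lambda_k$. Set $\ell_i=\max(k_i-b_i+1,0)$ for a leaf $i$, and $\ell_j=0$ for all other elements of $S$, including repeated copies of a leaf. Define $L=\sum_i\ell_i$.

\textbf{Rings.} For $i\in\Lambda_k$, call the pair $(i,k)$ \emph{blocked} if the centre $x$ of some leaf satisfies
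\[
\tfrac\kappa2\,2^{-k}\le\dist(x,x_i)\le16\cdot2^{-k}.
\]
Fix an integer $c_0$ with $40\cdot2^{-c_0}\le\kappa/4$. For a blocked pair, pick $y\in Z_{k+c_0}$ with $\dist(x,y)<\frac\kappa42^{-k}$. Then $0<\dist(y,x_i)\le17\cdot2^{-k}$, so $y\notin Z_k$. Thus $y$ is the centre of a leaf $i'$ with $k<b_{i'}\le k+c_0$. Given $i'$, there are $c_0$ choices for $k$. Then $x_i$ is determined, being the only point of $Z_k$ within $17\cdot2^{-k}$ of $y$. So there are at most $c_0n$ blocked pairs.

Let $\Lambda'$ be the set of leaves $i$ for which some $(i,k)$ with $b_i\le k\le k_i-3$ is not blocked. For these, let $e_i$ be the smallest such $k$, and put $\rho_i=2^{-e_i}$. Then
\[
\sum_{i\in\Lambda'}(k_i-e_i)\ge L-(c_0+3)n,
\]
which is the inequality in (b).

For admissibility, note that $8r_i\le\rho_i$, and that $\dist(x_i,z_l)\ge40\rho_i$ since $i\in\Lambda_{e_i}$. Take distinct $i,j\in\Lambda'$ with $\rho_j\le\rho_i$, and put $\delta=\dist(x_i,x_j)$. Both lie in $\Lambda_{e_j}$, so $\delta\ge40\rho_j$. Every point of $\bar B(x_j,8\rho_j)$ is therefore at distance between $4\delta/5$ and $6\delta/5$ from $x_i$. By \eqref{E:leaves}, $4\delta/5>8r_i$. As $(i,e_i)$ is not blocked, either $6\delta/5<\kappa\rho_i$ or $4\delta/5>8\rho_i$. This proves (b).

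\textbf{Counting.} The \emph{anchors} of level $k\ge k_0$ are the pairs $(k,x_i)$ with $i\in\Lambda$ and $b_i\le k\le k_i$, and the pairs $(k,z_l)$ with $k\le J$. We add one anchor of level $k_0-1$, so there are at most $1+L+NJ$ anchors. We attach each element $j$ of $S$ to an anchor. The root, and the elements with $k_j-\ell_j=k_0-1$, go to the extra anchor.

For any other element, put $k=k_j-\ell_j$. We attach $j$ to an anchor $(k,y)$ with $\dist(x_j,y)<80\cdot2^{-k}$. To see that one exists, take a leaf $i$ with $k_i\ge k$ and $\dist(x_i,x_j)<40\cdot2^{-k}$, and a point $y\in Z_k$ with $\dist(x_i,y)<40\cdot2^{-k}$. If $y$ is an insertion, or is $x_i$ with $i\in\Lambda_k$, then $(k,y)$ is an anchor. Otherwise $y=x_{i'}$ with $i'\in\Lambda_k\setminus\{i\}$. Then \eqref{E:leaves} forces $k_{i'}>k$, and $(k,y)$ is again an anchor.

List the anchors by increasing level, and the elements of $S$ in the order of their anchors. Record the number of elements attached to each anchor, the integer $\ell_j$ of each element, and the position of each element relative to its anchor. Given $J$, this record determines $S$. Indeed, a leaf $i$ that creates anchors of level $k$ is attached at level $b_i-1<k$, so the anchors of level $k$ are known once the lower levels are decoded. There are at most $C2^{d\ell_j}$ positions for $j$, so the number of records is at most
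\[
\binom{n+L+NJ}{n}\binom{n+L}{n}C^n2^{dL}.
\]
Since $\binom{n+x}n\le C_\eps^n2^{\eps x}$ for all $\eps>0$ and integers $x\geq 0$, we obtain (c).
\end{proof}

\subsection{Proof of Theorem \ref{T:main} assuming Proposition \ref{P:decoupling}}\label{SS:proofT}

\textbf{Step 1: cutting the covariance.} Let $\T_j$ be the set of smooth real functions $u$ on $\Sigma$, supported in $B_j$, with $\|\nabla^mu\|_\infty\le r_j^{-m}$ for $m=0,1,2$. If $u,v\in\T_j$, then $uv/4\in\T_j$. We claim that, for distinct $x,y\in K$,
\begin{equation}\label{E:cut}
G(x,y)=\sum_j\sum_{b\ge1}\lambda_{j,b}\,u_{j,b}(x)v_{j,b}(y),\qquad u_{j,b},v_{j,b}\in\T_j,\qquad\sup_j\sum_b|\lambda_{j,b}|<\infty .
\end{equation}
Take a smooth function $\phi$ on $[0,\infty)$, constant near $0$ and equal to $-\log r$ for $r\ge1$. With $\phi_k(r)=\phi(2^kr)+k\log2$,
\[
-\log r=\phi_{k_0}(r)+\sum_{k\ge k_0}(\phi_{k+1}-\phi_k)(r).
\]
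The $k$-th term is a fixed smooth function of $2^kr$, and it vanishes for $r\ge2^{-k}$. Apply this to $r=|x-y|$ in finitely many charts, glued by a partition of unity in $x$. Then $G$ minus the sum over $k$ is smooth near $K\times K$. We cut this remainder off, expand it in eigenfunctions of the Laplacian and assign it to the root.

Split the $k$-th term by a partition of unity in $x$ subordinate to the balls $B(x_j,2r_j)$ of level $k$. Each piece is supported in $B(x_j,2r_j)\times B(x_j,4r_j)$, and after rescaling by $r_j$ each of its derivatives is bounded uniformly in $j$. Expanding it in a real Fourier series and multiplying by cutoffs gives \eqref{E:cut}. Setting $y=z_l$ expands $h_l$, $l\le N$, using only cells with $z_l\in B_j$. On $K$, the other $h_l$ are multiples of elements of $\T_*$.

\medskip

\textbf{Step 2: differentiation.} Fix $t>0$. For a finite measure $\nu$ on $K$ put $F_t(\nu)=e^{-t|\nu|}$. Let $\mathcal F$ be the class of functions
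\[
F(\nu)=P(\nu(f_1),\dots,\nu(f_b))F_t(\nu),
\]
with $P$ a polynomial and $f_1,\dots,f_b$ continuous. Their functional derivatives $F'(\nu;x)$ and $F''(\nu;x,y)$ are bounded by $C_Fe^{-t|\nu|/2}$. Define $\partial_uF(\nu)=\frac d{ds}F(e^{su}\nu)|_{s=0}$. These operators commute, preserve $\mathcal F$, and satisfy
\[
\partial_uF=\int uF'\,d\nu,\qquad(\partial_u\partial_v-\partial_{uv})F=\iint u(x)v(y)F''\,\nu(dx)\nu(dy).
\]
For $\zeta=(\zeta_0,\dots,\zeta_{N'})\in\C^{1+N'}$, consider
\begin{equation}\label{E:gen}
\mathcal A_\zeta F(\nu)=\frac{\zeta_0}2\iint G\,F''\,d\nu\,d\nu+\sum_{l\geq1}\zeta_l\int h_lF'\,d\nu=\sum_\iota\lambda_\iota(\zeta)\,\D_\iota F(\nu).
\end{equation}
The last expression comes from Step 1. Each index $\iota$ belongs to a cell $j$. The operator $\D_\iota$ is either $\partial_u\partial_v-\partial_{uv}$ (second order) or $\partial_u$ (first order), with $u,v\in\T_j$. First order operators occur only when $j=*$ or $B_j$ contains an insertion. The coefficients are linear in $\zeta$, and within each cell $\sum_\iota|\lambda_\iota(\zeta)|\le C|\zeta|$.

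For $\nu\le M$, the terms of level $k$ in \eqref{E:gen} have total absolute value at most $C_F|\zeta|\,\omega_{k-4}$, because
\[
e^{-t|\nu|/2}(1+|\nu|)\sup_x\nu(B(x,2^{4-k}))\le C_t\,\omega_{k-4}.
\]
By Lemma~\ref{L:moments}(iii), the series converges in $L^1$, and $M$ has no atoms.

We claim that for $\theta,\theta+\zeta\in\Omega$ and $F\in\mathcal F$,
\begin{equation}\label{E:duhamel}
\E F(M_{\theta+\zeta})-\E F(M_\theta)=\int_0^1\E[\mathcal A_\zeta F(M_{\theta+v\zeta})]\,dv .
\end{equation}
The set $\Omega$ is convex, so the right side makes sense. First remove $\delta$-balls around the insertions from $\sigma$, and mollify $X$ at scale $\eps$. Then \eqref{E:duhamel} is Gaussian integration by parts, with the mollified covariance $G_\eps$ in place of $G$.

Let $\eps\to0$. The mollified chaos converges weakly in probability, and $G_\eps\to G$ locally uniformly off the diagonal. Also $|G_\eps|\le C+\log_+(1/\dist)$. By Kahane's inequality, Lemma~\ref{L:moments}(i) for $p>1$ holds uniformly in $\eps$, and hence so does (iii) for fixed $\delta$. The contribution of $\{\dist(x,y)\le2^{-k}\}$ to the double integral therefore has expectation $O(k2^{-\eta k})$, uniformly in $\eps$, and we can pass to the limit. Finally let $\delta\to0$, using $C_F|\zeta|(1+\sum_k\omega_k)$ as a dominating variable. This proves \eqref{E:duhamel}.

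\medskip

\textbf{Step 3: the bound on one term.} Let $\iota_1,\dots,\iota_n$ be indices and $S$ the multiset of their cells. Let $n_j$ be the multiplicity of $j$ in $S$ and $S!=\prod_jn_j!$. We show that, for all $m\ge0$ and $D>0$,
\begin{equation}\label{E:term}
\big|\E[\partial_1^m\D_{\iota_1}\cdots\D_{\iota_n}F_t(M)]\big|\le C_D\,C^{n+m}\sqrt{m!}\;S!\;2^{-(d+\eta)L-\eta J}(1+t)^{-D}.
\end{equation}
Here $\partial_1$ corresponds to the constant function $1\in\T_*$, and $C$ and $\eta$ do not depend on $D$. For $n=0$ we take $L=J=0$ and $\Lambda=\emptyset$.

Apply Lemma~\ref{L:cells}. For each leaf $i\in\Lambda$, choose one of the $n$ operators belonging to it, and let $o_i\in\{1,2\}$ be its order. Let $H\in\mathcal F$ be the result of applying the chosen operators to $F_t$. Their supports are disjoint, so each simply multiplies $F_t$ by $t^2\nu(u)\nu(v)$ or by $-t\nu(u)$. Using disjointness again,
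\[
|H(M)|\le e^{-t|M|}\prod_{i\in\Lambda}(tM(B_i))^{o_i}\le C^ne^{-2t|M|/3}\prod_{i\in\Lambda}\min(1,tM(B_i))^{o_i}.
\]
If $i\in\Lambda'$, then $B_i$ contains no insertion, so $o_i=2\ge p+\frac12$. The rings $\Rg_i=\Rg(x_i,\rho_i)$ are disjoint, so
\[
e^{-t|M|/3}\le C^n\prod_{i\in\Lambda'}(tM(\Rg_i))^{-p}.
\]
We spend the power $p$ at each $i\in\Lambda'$, and the power $\frac12$ at a leaf of level $J$. The powers of $t$ cancel in the ratios, and we get
\[
|H(M)|\le C^n\prod_{i\in\Lambda'}\Big(\frac{M(B_i)}{M(\Rg_i)}\Big)^p\;\big((1+t)\,\omega_{J-3}\big)^{1/2}\,e^{-t|M|/3},
\]
where the middle factor is omitted if $J=0$.

Define $q'>3$ by $1/q+3/q'=1$. By Lemma~\ref{L:moments}(iii), $\|\omega_{J-3}^{1/2}\|_{q'}\le C2^{-\eta J}$. By Lemma~\ref{L:moments}(ii), applied to a ball away from the insertions, $\|e^{-t|M|/3}\|_{q'}\le C_D(1+t)^{-D-1}$. With Proposition~\ref{P:decoupling} and Lemma~\ref{L:cells}(b), H\"older's inequality gives, for any random variable $W$,
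\begin{equation}\label{E:holder}
|\E[WH(M)]|\le C_DC^n2^{-(d+\eta)L-\eta J}(1+t)^{-D}\|W\|_{q'}.
\end{equation}

Now expand the operators that were not chosen, together with $\partial_1^m$. This gives at most $2^n$ terms $\partial_{u_1}\cdots\partial_{u_{m'}}H$, with coefficients bounded by $4^n$ and $u_a\in\T_{j(a)}$. A non-root cell $j$ occurs $m_j\le2n_j$ times, and the root occurs $m_*\le2n_*+m$ times. Shifting $X$ by $u/\gamma$ multiplies $M$ by $e^u$. Hence Lemma~\ref{L:field}(ii) and the Cameron--Martin formula give
\[
\E[\partial_{u_1}\cdots\partial_{u_{m'}}H(M)]=\gamma^{-m'}\E[WH(M)],\qquad W=\wick{\xi_{u_1}\cdots\xi_{u_{m'}}}.
\]
By hypercontractivity and the Fock space isometry \cite[Chapters 4 and 5]{Janson}, and since $u\mapsto\xi_u$ is bounded,
\[
\|W\|_{q'}^2\le C^{m'}\|W\|_2^2\le C^{m'}\per\big(\langle u_a,u_b\rangle_{H^1}\big)_{a,b\le m'},
\]
where $\per$ denotes the permanent.

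If $u\in\T_j$, $v\in\T_{j'}$ and $r_{j'}\le r_j$, then
\[
|\langle u,v\rangle_{H^1}|\le\|u-\Delta u\|_\infty\|v\|_1\le C(r_{j'}/r_j)^2,
\]
and the inner product vanishes unless $B_j$ meets $B_{j'}$. Let $T_{jj'}=T_{j'j}$ denote this bound, set to zero for disjoint balls. The ball $B_j$ meets $O((r_j/r_{j'})^2)$ balls at each finer level and $O(1)$ at each coarser level. Therefore
\[
\sum_{j'}T_{jj'}\,r_{j'}\le Cr_j .
\]
For a permutation $\pi$, we have $\prod_ar_{j(\pi(a))}/r_{j(a)}=1$. At most $\prod_jm_j!$ permutations induce the same map $a\mapsto j(\pi(a))$. So the permanent is at most
\[
\prod_jm_j!\;\prod_{a\le m'}\sum_{j'}T_{j(a)j'}\frac{r_{j'}}{r_{j(a)}}\le C^{m'}\prod_jm_j!\le C^{n+m}\,m!\,(S!)^2 .
\]
Together with \eqref{E:holder}, this proves \eqref{E:term}.

\medskip

\textbf{Step 4: summation.} Define a homogeneous polynomial of degree $n$ in $\zeta$ by
\[
P_{n,m}(\theta,t;\zeta)=\frac1{n!}\sum_{\iota_1,\dots,\iota_n}\lambda_{\iota_1}(\zeta)\cdots\lambda_{\iota_n}(\zeta)\,\E[\partial_1^m\D_{\iota_1}\cdots\D_{\iota_n}F_t(M_\theta)].
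\]
A multiset $S$ arises from $n!/S!$ sequences of cells. Lemma~\ref{L:cells}(c) with $\eps=\eta/2$ gives
\[
\sum_{|S|=n}2^{-(d+\eta)L-\eta J}\le C^n.
\]
By \eqref{E:term}, the series defining $P_{n,m}$ thus converges absolutely, and for all complex $\zeta$,
\begin{equation}\label{E:poly}
|P_{n,m}(\theta,t;\zeta)|\le C_D\,C^{n+m}\sqrt{m!}\;|\zeta|^n(1+t)^{-D}.
\end{equation}

Let $\mathcal Z(\theta,t)=\E F_t(M_\theta)$, so that $(t\partial_t)^m\mathcal Z=\E[\partial_1^mF_t(M_\theta)]$. Fix $\theta\in\Omega$ and let $\Theta$ be a closed ball around it. For real $\zeta$ with $\theta+\zeta\in\Theta$, iterating \eqref{E:duhamel} gives
\[
(t\partial_t)^m\mathcal Z(\theta+\zeta,t)=\sum_{k<n}P_{k,m}(\theta,t;\zeta)+n\int_0^1(1-v)^{n-1}P_{n,m}(\theta+v\zeta,t;\zeta)\,dv .
\]
The absolute convergence above justifies exchanging sums and integrals. For $|\zeta|\le1/(2C)$, the remainder tends to zero by \eqref{E:poly}. The resulting series converges on a complex ball around $\theta$ whose radius does not depend on $t$, $m$ or $D$. On this ball,
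\begin{equation}\label{E:final}
|(t\partial_t)^m\mathcal Z(\theta+\zeta,t)|\le C_D\,C^m\sqrt{m!}\,(1+t)^{-D}.
\end{equation}
The extensions to two such balls agree on their intersection, which is convex and, if nonempty, contains an open set of real points. Let $\widetilde\Omega$ be the union of the balls. This proves (i).

For $\operatorname{Re}s>0$ and real $\theta$,
\[
\E[|M_\theta|^{-s}]=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}\mathcal Z(\theta,t)\,dt .
\]
By \eqref{E:final}, the right side is holomorphic on $\widetilde\Omega\times\{\operatorname{Re}s>0\}$, which proves (ii).

Finally take $s=1+iy$. After $m$ integrations by parts, \eqref{E:final} bounds the integral by $C^{m+1}\sqrt{m!}\,|s|^{-m}$. Optimising in $m$ gives $Ce^{-cy^2}$, locally uniformly on $\widetilde\Omega$. Since $|\Gamma(1+iy)|^{-1}\le Ce^{\pi|y|/2}$, the continued moments also have Gaussian decay in $y$. By Fourier inversion, $|M_\theta|$ has the density
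\[
\varrho_\theta(e^u)=\frac1{2\pi}\int_\R e^{iyu}\,\E[|M_\theta|^{-1-iy}]\,dy,
\]
and this formula extends holomorphically to $\widetilde\Omega\times\C$. This proves (iii). \qed

\subsection{Proof of Proposition \ref{P:decoupling}}\label{SS:proofP}

Order the family so that $\rho_1\ge\dots\ge\rho_n$. In this section write $B_i=B(x_i,r_i)$ and $\Rg_i=\Rg(x_i,\rho_i)$. Define the discs
\[
D_i=\{|\psi_{x_i}|<4\rho_i\},\qquad D_i'=\{|\psi_{x_i}|<2\rho_i\}.
\]
Then $B(x_i,\rho_i)\subset D_i'\subset D_i\subset B(x_i,8\rho_i)$. The collars $D_i\setminus D_i'$ lie in the rings $\Rg_i$, so they are disjoint. By the choice of $\kappa$, there is a ball $E_i\subset\Rg_i\cap D_i'$ of radius $\kappa\rho_i$ centred on $K$.

Use the coupling $X=X_0+R$ of Lemma~\ref{L:field}. By the Markov property, $X_0=X^i+\varphi_i$, where $X^i$ is a Dirichlet free field in $D_i$ and $\varphi_i$ is harmonic in $D_i$. Modulo constants, $X_0$ is the standard Gaussian field on $H^1(\Sigma)/\R$ with the normalised Dirichlet norm, and $X^i$ is its projection on $H^1_0(D_i)$. Put
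\[
M^i=\wick{e^{\gamma X^i}}\,\sigma,\qquad Y_i=\frac{M^i(B_i)}{M^i(E_i)}.
\]
On $D_i'$, the measure $M$ is within constant factors of $w\,\rho_i^{\gamma^2/2}e^{\gamma(\varphi_i+R)}M^i$. As $\dist(x_i,z_l)\ge16\rho_i$, the weight $w$ varies on $D_i'$ by a bounded factor. Hence
\begin{equation}\label{E:ratio}
\prod_i\frac{M(B_i)}{M(\Rg_i)}\le C^ne^{\gamma(O+O')}\prod_iY_i,\qquad O=\sum_i\osc_{D_i'}\varphi_i,\quad O'=\sum_i\osc_{D_i'}R .
\end{equation}

\textbf{The variables $Y_i$ are independent.} Let $i<j$. The connected set $\bar B(x_j,8\rho_j)$ avoids $\Rg_i$, so either $D_j\cap D_i=\emptyset$ or $D_j\subset D_i$. In the first case, $H^1_0(D_i)$ is orthogonal to $H^1_0(D_j)$. In the second, $\bar D_j$ is disjoint from $\bar B_i\cup\bar E_i$, so $Y_i$ is a function of $X^i-X^j$. This is the projection on the orthogonal complement of $H^1_0(D_j)$ in $H^1_0(D_i)$. In both cases $Y_i$ is measurable with respect to the projection of the field on $H^1_0(D_j)^\perp$. So $Y_j$ is independent of $(Y_1,\dots,Y_{j-1})$.

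\textbf{Moments of $Y_i$.} Fix $p'\in(1,3/2)$ with $p'<2d/\gamma^2$ on $\Theta$, so that $\tau(p')>d$. Choose $p\in(1,p')$ close enough to $p'$ that $p\,\tau(p')/p'\ge d+\eta$ on $\Theta$, for some $\eta>0$. Then choose $1<q<q_1<p'/p$.

Map $D_i$ to the unit disc by $\psi_{x_i}/(4\rho_i)$, and multiply $\sigma$ by $\rho_i^{-d}$. The field $X^i$ becomes the Dirichlet free field of the unit disc, and the constants in \eqref{E:reg} change by bounded factors. The sets $B_i$ and $E_i$ are mapped into the disc of radius $1/2$. The image of $B_i$ has diameter $O(r_i/\rho_i)$, and the image of $E_i$ contains a ball of fixed radius centred on the support of the measure. Apply Lemma~\ref{L:moments}(i) with exponent $p'$ to the numerator of $Y_i$, and Lemma~\ref{L:moments}(ii) to its denominator. H\"older's inequality gives $\|Y_i\|_{pq_1}\le C(r_i/\rho_i)^{\tau(p')/p'}$. By independence,
\begin{equation}\label{E:Y}
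\Big\|\prod_iY_i^p\Big\|_{q_1}\le C^n\prod_i(r_i/\rho_i)^{d+\eta}.
\end{equation}

\textbf{The oscillations.} We claim that for each fixed $\lambda>0$,
\begin{equation}\label{E:osc}
\E[e^{\lambda O}]+\E[e^{\lambda O'}]\le C_\lambda^n .
\end{equation}
In the unit disc coordinate, the increments of $\varphi_i$ have the covariance of a field with kernel $-\log|1-x\bar y|$ plus a function with uniformly bounded derivatives. So $\nabla\varphi_i$ has bounded variance on the disc of radius $3/4$. By the mean value property, $\E[\osc_{D_i'}\varphi_i]\le C$, and thus $\E[O]\le Cn$.

Next, for $h\in H^1(\Sigma)$, let $\varphi_i^h$ be the harmonic extension to $D_i$ of the trace of $h$ on $\partial D_i$. The Poisson formula, and the trace and Poincar\'e inequalities on the annulus $\{1/2<|x|<1\}$, give
\[
\osc_{D_i'}\varphi_i^h\le C\|\nabla h\|_{L^2(D_i\setminus D_i')}.
\]
The constant does not depend on $i$, by conformal invariance of the Dirichlet integral. The collars are disjoint, so the sum over $i$ is at most $C\sqrt n\,\|\nabla h\|_{L^2(\Sigma)}$. Thus $O$ is a seminorm of $X_0$ that is $C\sqrt n$-Lipschitz in the Cameron--Martin directions. Gaussian concentration yields $\E[e^{\lambda O}]\le e^{C\lambda n+C\lambda^2n}$.

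The collars have area at least $c\rho_i^2$, so $\sum_i\rho_i^2\le C$ and $O'\le C\sqrt n\,\|\nabla R\|_\infty$. The variable $\|\nabla R\|_\infty$ has Gaussian tails, which completes the proof of \eqref{E:osc}.

Raise \eqref{E:ratio} to the power $p$ and apply H\"older's inequality, using $q<q_1$. The bounds \eqref{E:Y} and \eqref{E:osc} give the proposition. \qed

\subsection{Liouville theory}\label{SS:liouville}

Let $\sigma$ be the area measure of $\Sigma$, so that $d=2$. In \cite{DKRV,GRV}, the correlation functions are defined by integrating out the constant mode of the field and applying Girsanov's theorem. In the Seiberg region the definition takes the form
\[
\Big\langle\prod_lV_{\alpha_l}(z_l)\Big\rangle=c_\Sigma\,e^{\mathcal P(\alpha,Q)}\,\frac{\mu^{-s}\Gamma(s)}{\gamma}\;\E\Big[\Big(\int_\Sigma e^{\gamma\sum_l\alpha_lG_0(z_l,\cdot)+\gamma Qh+\gamma^2h'}\,\wick{e^{\gamma X_0}}\,d\sigma\Big)^{-s}\Big],
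\]
where $s=(\sum_l\alpha_l-Q\chi(\Sigma))/\gamma>0$. The constant $c_\Sigma$ depends only on the surface, and $\mathcal P$ is a quadratic polynomial. The functions $h$ and $h'$ are smooth and independent of the parameters. They come from the curvature term and from the regular part of $G_0$ on the diagonal.

\begin{proof}[Proof of Theorem \ref{T:liouville}]
The field $X_0$ violates \eqref{E:nondeg}, because its mean is zero. Let $X=X_0+\xi$, with $\xi$ an independent standard Gaussian. Then $G=G_0+1$, and \eqref{E:nondeg} holds. Replacing $(X_0,G_0)$ by $(X,G)$ multiplies the expectation above by
\[
\exp\Big(\frac{\gamma^2}2s(s+1)-s\gamma\sum_l\alpha_l\Big),
\]
which is holomorphic in the parameters and never vanishes. After this replacement, the expectation is $\E[|M_\theta|^{-s}]$ with $h_{N+1}=h$, $h_{N+2}=h'$ and
\[
\theta=(\gamma^2,\gamma\alpha_1,\dots,\gamma\alpha_N,\gamma Q,\gamma^2).
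\]
Since $\gamma Q=2+\gamma^2/2$, the conditions $0<\gamma<2$ and $\alpha_l<Q$ say exactly that $\theta\in\Omega$. The map $(\gamma,\alpha)\mapsto(\theta,s)$ is holomorphic for $\gamma\ne0$, and Theorem~\ref{T:main}(ii) applies.
\end{proof}

The same device covers the free field on the circle, which is the setting of the question in \cite{AJJ1,AJJ2}. On the equator of the round sphere, $X_0+\xi$ is the circle field plus an independent Gaussian constant. Take $\sigma$ to be arc length, so that $d=1$. Theorem~\ref{T:main}(ii) then shows that the negative moments of the circle chaos are analytic for $\gamma\in(0,\sqrt2)$, for any smooth positive weight and any insertions allowed by $\Omega$. For the constant weight and normalised length, they equal $\Gamma(1+s\gamma^2/2)\Gamma(1-\gamma^2/2)^s$ by \cite{Remy}. The analyticity visible in this formula therefore does not depend on its exact solvability.

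\begin{thebibliography}{99}
\small

\bibitem{AJJ1} J. Aru, A. Jego and J. Junnila. Density of imaginary multiplicative chaos via Malliavin calculus. \emph{Probab. Theory Related Fields} 184 (2022).

\bibitem{AJJ2} J. Aru, A. Jego and J. Junnila. The density of imaginary multiplicative chaos is positive. arXiv preprint, 2024.

\bibitem{BF} G. Battle and P. Federbush. A phase cell cluster expansion for Euclidean field theories. \emph{Ann. Physics} 142 (1982).

\bibitem{BP} N. Berestycki and E. Powell. \emph{Gaussian Free Field and Liouville Quantum Gravity}. Cambridge University Press; arXiv:2404.16642.

\bibitem{DKRV} F. David, A. Kupiainen, R. Rhodes and V. Vargas. Liouville quantum gravity on the Riemann sphere. \emph{Comm. Math. Phys.} 342 (2016).

\bibitem{GJ} J. Glimm and A. Jaffe. Positivity of the $\phi^4_3$ Hamiltonian. \emph{Fortschr. Phys.} 21 (1973).

\bibitem{GKRV} C. Guillarmou, A. Kupiainen, R. Rhodes and V. Vargas. Segal's axioms and bootstrap for Liouville theory. arXiv:2112.14859.

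\bibitem{GRV} C. Guillarmou, R. Rhodes and V. Vargas. Polyakov's formulation of $2d$ bosonic string theory. \emph{Publ. Math. IH\'ES} 130 (2019).

\bibitem{Janson} S. Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem{Jego} A. Jego. Derivatives of Gaussian multiplicative chaos. arXiv:2601.19614.

\bibitem{JSW} J. Junnila, E. Saksman and C. Webb. Decompositions of log-correlated fields with applications. \emph{Ann. Appl. Probab.} 29 (2019).

\bibitem{Kahane} J.-P. Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9 (1985).

\bibitem{KRV} A. Kupiainen, R. Rhodes and V. Vargas. Integrability of Liouville theory: proof of the DOZZ formula. \emph{Ann. of Math.} 191 (2020).

\bibitem{Lacoin} H. Lacoin. A universality result for subcritical complex Gaussian multiplicative chaos. \emph{Ann. Appl. Probab.} 32 (2022).

\bibitem{Remy} G. Remy. The Fyodorov--Bouchaud formula and Liouville conformal field theory. \emph{Duke Math. J.} 169 (2020).

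\bibitem{RZ} G. Remy and T. Zhu. The distribution of Gaussian multiplicative chaos on the unit interval. \emph{Ann. Probab.} 48 (2020).

\bibitem{Ribault} S. Ribault. Conformal field theory on the plane. arXiv:1406.4290.

\end{thebibliography}

\end{document}
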